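\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\M}{\mathcal M}
\newcommand{\MM}{\overline{\mathcal M}}
\newcommand{\BB}{\overline B}
\newcommand{\XX}{\overline X}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathbb L}
\newcommand{\OO}{\mathcal O}
\newcommand{\sym}{\mathbb S}
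\newcommand{\one}{\mathbf 1}
\newcommand{\ext}{{\textstyle\bigwedge}}

\title{Cusp form motives and theta series in every genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Petersen identified the alternating cohomology of the moduli space of stable $n$-pointed genus one curves with level structure with the cohomology attached to elliptic cusp forms. We extend this to arbitrary genus and arbitrary level. The alternating part of the Chow motive is an explicit sum of Chow motives which realize the intersection cohomology of symmetric powers of the standard local system. For $g\ge3$ we compute the lowest alternating cohomology. On the compact space, for $n\geq4$, it lies in degree $n+1$ and comes from elliptic cusp forms of weight $n$. On the open space, for $n\ge g+2$, it lies in degree $n+g-1$, and an Eichler--Shimura isomorphism identifies it with binary theta series. The main step is to show that every Teichm\"uller modular form of weight $\Sym^j\otimes\det$ with $j>g$, for any finite index subgroup of the mapping class group, is a Siegel modular form.
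\end{abstract}

\maketitle

\section{Introduction}

The Eichler--Shimura isomorphism places cusp forms of weight $k+2$ in the cohomology of a modular curve with coefficients in $\Sym^k\V$, where $\V$ is the first cohomology of the universal curve. This is the source of Deligne's Galois representations \cite{deligne} and of Scholl's motives \cite{scholl}, both of which are found in desingularized fibered powers of the universal curve.

Manin asked whether spaces of stable pointed curves could serve instead. Consani and Faber \cite{cf} showed that they can in level one. Petersen \cite{petersen} used admissible covers to treat every level $m$, proving that for $n>1$
\begin{equation}\label{genusone}
H^\bullet(\MM_{1,n}(m))[\sgn]=H^n(\MM_{1,n}(m))[\sgn]\cong H^1_!(\M_{1,1}(m),\Sym^{n-1}\V).
\end{equation}
Here $[\sgn]$ is the part on which $\sym_n$ acts by the sign character, and $H^1_!$ is parabolic cohomology.

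Consani and Faber regarded genus one as a first step towards higher genus. In genus two and level one, the equivariant cohomology can now be computed from automorphic forms \cite{petersenA2,kiem}. For arbitrary genus in level one, much is known in small degrees, for instance in degrees $11$, $13$ and $15$ \cite{clp,clpw,bikl}. Cohomology with symplectic coefficients is known in degree one for abelian levels \cite{hain}, and in a stable range in level one \cite{looijenga,mppr}. These results do not give an analogue of \eqref{genusone} in higher genus. We provide one, for admissible $G$-covers with $G$ any finite group, and more generally for any finite index subgroup $\Gamma$ of the mapping class group. Write $X_n\subset\XX_n$ for the corresponding cover of $\M_{g,n}\subset\MM_{g,n}$.

In Section 3 we decompose the alternating part of the motive modulo rational equivalence. Theorem \ref{motive} gives an isomorphism of Chow motives
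\[
h(\XX_n)[\sgn]\cong\bigoplus_{k+e+s=n}\mathsf S_{k,e}\otimes\LL^e\otimes\ext^s(\one\oplus\LL),
\]
where $\mathsf S_{k,e}$ realizes the intersection cohomology of $\Sym^k\V$, twisted by a sign, on the space of stable curves with $e$ chosen separating nodes. Nonseparating nodes never produce a summand. In genus one only $e=0$ occurs, and \eqref{genusone} follows.

For $g\ge3$ the two halves of \eqref{genusone}, the compact space and the Eichler--Shimura theory of the interior, lead to different modular forms. On the compact space the alternating cohomology vanishes in degrees $\le n$ when $n\geq4$, and (Theorem \ref{cusp})
\[
H^{n+1}(\XX_n)[\sgn]\cong\bigoplus_D H^1_!(Y_D,\Sym^{n-2}\V)(-1),
\]
with one modular curve $Y_D$ for each boundary divisor of elliptic tails. On the interior it vanishes in degrees $<j=n+g-1$ when $n\ge g+2$, and (Theorem \ref{ES})
\[
H^j(X_n,\CC)[\sgn]\cong H^g(\Gamma,\Sym^{n-1}\CC^{2g})\cong M_j(\overline\Gamma)\oplus\overline{M_j(\overline\Gamma)}.
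\]
Here $\overline\Gamma$ is the image of $\Gamma$ in $\Sp(2g,\Z)$, and $M_j(\overline\Gamma)$ is the space of Siegel modular forms of weight $\Sym^j\otimes\det$. It consists of theta series of binary quadratic forms. Thus this cohomology group is known for every finite index subgroup, and depends only on its symplectic image. We do not compute the groups of higher degree.

Section 4 relates the interior to Teichm\"uller modular forms. It uses Nori's Hodge-theoretic argument \cite{nori}, which Fakhruddin \cite{fakhruddin} applied to abelian varieties, and a Koszul computation in the spirit of \cite{green}. Teichm\"uller modular forms are not in general Siegel modular forms, as the square root of $\chi_{18}$ in genus three shows. In Section 5 we prove that they are in the weights at hand. The reason is that they satisfy a differential equation which allows one to differentiate them in directions transverse to the locus of Jacobians. Section 6 deduces the two cohomological theorems.

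\section{Background}

\subsection{Level structures}
We work over a subfield $K$ of $\CC$, and from Section 4 on we take $K=\CC$. Fix $g\ge1$ and $n_0\geq0$ with $2g-2+n_0>0$, and put $\MM=\MM_{g,n_0}$. The markings $n_0$ serve to include genus one.

\begin{defn}
A \emph{level structure} is a proper quasi-finite morphism $\BB\to\MM$ from a smooth Deligne--Mumford stack, which \'etale locally is obtained by extracting roots $t_i=s_i^{m_i}$ of the smoothing parameters $t_i$ of the nodes. We put $\XX_n=\BB\times_{\MM}\MM_{g,n_0+n}$. The loci of smooth curves are denoted $B$ and $X_n$.
\end{defn}

Any union of components of a stack of admissible $G$-covers is a level structure \cite[\S3]{acv}. Also, let $\Gamma$ have finite index in the mapping class group, and suppose it contains the $N$th power of every Dehn twist. By Abhyankar's lemma the cover defined by $\Gamma$ extends to a finite \'etale cover of the stack of $N$th roots of the branches of the boundary \cite[\S4]{mo}. This is a level structure with all $m_i=N$.

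The local equations of $\XX_n$ are $s_i^{m_i}=\prod_l u_{il}$, so it is normal with quotient singularities. For admissible covers, the stack of covers with $n$ further unramified markings is proper and quasi-finite over $\XX_n$, and agrees with it over $X_n$. By Zariski's main theorem the two have the same coarse space. In particular, the spaces $\MM_{g,n}(m)$ of \cite{petersen} are included.

\subsection{Motives}
We use motivic sheaves with rational coefficients and their six operations \cite{cd}, extended to stacks by descent \cite[Appendix A]{khan}. The Betti and $\ell$-adic realizations commute with these operations \cite{ayoub,cdetale}, and our constructions apply equally to mixed Hodge modules. For $f\colon X\to S$ write $h_S(X)=f_*\one$, and put $\LL=\one(-1)[-2]$. Isomorphisms of constructible motives can be checked at geometric points. The coarse space of $\XX_n$ is that of a smooth proper stack \cite[2.8]{vistoli}, so $h(\XX_n)=h_K(\XX_n)$ is a Chow motive \cite{choudhury}.

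\subsection{Modular forms}\label{forms}
Let $g\ge3$ and $n_0=0$, and let $B$ be connected. Let $\Gamma\subset\Mod_g$ and $\overline\Gamma\subset\Sp(2g,\Z)$ be the images of its fundamental group, and let $\E$ be the Hodge bundle. We write
\[
T_j(\Gamma)=H^0(B,\Sym^j\E\otimes\det\E)
\]
for the space of (algebraic) Teichm\"uller modular forms of weight $\Sym^j\otimes\det$.

A symplectic basis $a_\alpha,b_\alpha$ of homology determines normalized differentials $\omega_1,\dots,\omega_g$ and a period matrix $\tau\in\mathfrak H_g$. In this frame, $f\in T_j(\Gamma)$ is a function on Teichm\"uller space with values in $\Sym^j\CC^g$. Its factor of automorphy is $\det J\cdot\Sym^jJ$, where $J=C\tau+D$. Holomorphic functions on $\mathfrak H_g$ with the same law under $\overline\Gamma$ form the space $M_j(\overline\Gamma)$.

The group $\overline\Gamma$ is a congruence subgroup \cite{bms}. By the theory of singular modular forms \cite{howe,freitag}, for $j\geq1$ every element of $M_j(\overline\Gamma)$ is a finite sum of series
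\begin{equation}\label{theta}
\sum_{v\in\Q(\sqrt{-d})^g}\phi(v)\,v^j\exp(2\pi i\,c\,\bar v^t\tau v).
\end{equation}
Here $c,d\in\Q_{>0}$, and $\phi$ is supported on a lattice and periodic under a sublattice of finite index. Conversely, each such series is modular for some congruence subgroup.

The fiber of $\Omega^1_{\BB}(\log)$ at a stable curve $C$ is $H^0(C,\omega_C^2)$. We scale this identification so that $d\tau_{\alpha\beta}=\omega_\alpha\omega_\beta$ (Rauch's formula). A symplectic basis is \emph{adapted} to $P\in\BB$ if all vanishing cycles $c_i$ at $P$ lie in $\Z^g=\langle a_1,\dots,a_g\rangle$. The $\omega_\alpha$ then trivialize $\E$ near $P$, and
\begin{equation}\label{log}
\tau=\frac1{2\pi i}\sum_i c_ic_i^t\log t_i+(\text{holomorphic}).
\end{equation}

\section{Comparison of stable curves and fibered powers}

Let $\mathcal C\to\MM$ be the universal curve. Exterior powers of motives are taken in the categorical sense, so on odd cohomology they realize to symmetric powers.

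\begin{prop}\label{contraction}
The contraction $\MM_{g,n_0+n}\to\mathcal C^n$ induces an isomorphism $\ext^nh_{\MM}(\mathcal C)\cong h_{\MM}(\MM_{g,n_0+n})[\sgn]$.
\end{prop}

\begin{proof}
We first show that for $a\ge2$ the motive of $\MM_{0,a+2}$ has no $\sym_a$-alternating part; compare the length bounds of \cite{fp}. It is a sum of powers of $\LL$, and its cohomology is spanned by classes of boundary strata \cite{keel}. A stratum of positive dimension parametrizes curves with fewer than $a$ components. Two of the $a$ points then lie on one component, so the class is fixed by a transposition. The class of a point is invariant as well. This proves the claim. It also holds for $\MM_{0,a+1}$, whose motive is an equivariant summand of that of $\MM_{0,a+2}$.

By proper base change we may fix a stable curve $C$ over an algebraically closed field. Push forward to $C^n/\sym_n$ and consider a geometric point $\sum a_ix_i$, with the $x_i$ distinct. We must compare the motive of a point with that of a fiber of the contraction, after taking alternating parts for $\prod\sym_{a_i}$. Up to universal homeomorphism, the fiber is a product over those $i$ with $a_i\ge2$. The factor is $\MM_{0,a_i+2}$ if $x_i$ is a node or a marking, and $\MM_{0,a_i+1}$ otherwise. If all $a_i=1$ the fiber is a point. If not, both alternating parts vanish.
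\end{proof}

Let $\nu_e\colon\Delta^{(e)}\to\MM$ be the finite unramified map from the smooth stack of stable curves with a chosen set of $e$ separating nodes. Ordering these nodes and choosing a branch at each defines a torsor under the group of signed $e\times e$ permutation matrices. Its determinant defines a rank one Artin motive $\eta_e$ on $\Delta^{(e)}$. We have
\begin{equation}\label{eta}
\ext^e(\nu_{1*}\eta_1)=\nu_{e*}\eta_e,
\end{equation}
since the components of the $e$th fibered power of $\Delta^{(1)}$ on which two nodes coincide have no alternating part.

The next statement is a motivic form of the decomposition theorem for the universal curve, for which see \cite{hodgemodules}.

\begin{prop}\label{curve}
There is a decomposition
\[h_{\MM}(\mathcal C)\cong\one\oplus(\LL\otimes\nu_{1*}\eta_1)\oplus\LL\oplus\mathsf V.\]
Suppose $C$ has $c$ nonseparating nodes and its dual graph has first Betti number $b$. Then the stalk at $C$ of the realization of $\mathsf V$ is $H^1(C)$ in degree $1$, has dimension $c-b$ in degree $2$, and vanishes in other degrees.
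\end{prop}

\begin{proof}
Over the double cover $\tilde\Delta\to\Delta^{(1)}$ which chooses a branch, the universal curve is a union $\mathcal C'\cup\mathcal C''$ of two families with smooth total spaces. Define maps $\alpha_0,\alpha_1,\alpha_2$ from the first three summands to $h_{\MM}(\mathcal C)$. The map $\alpha_0$ is pullback. The map $\alpha_1$ is the anti-invariant part of pullback from $\tilde\Delta$ to $\mathcal C'$ followed by pushforward to $\mathcal C$. The map $\alpha_2$ is pullback followed by multiplication with a rational divisor class of relative degree one. Their transposes give maps $\beta_2,\beta_1,\beta_0$ in the other direction.

For $i>l$ the map $\beta_i\alpha_l$ factors through pullback followed by pushforward along a family of curves, so it is zero. The maps $\beta_0\alpha_0$ and $\beta_2\alpha_2$ are identities. An endomorphism of $h_{\MM}(\tilde\Delta)$ is a top-dimensional cycle on $\tilde\Delta\times_{\MM}\tilde\Delta$, so $\beta_1\alpha_1$ can be computed at generic points. There it is the action of the intersection matrix $\left(\begin{smallmatrix}-1&1\\1&-1\end{smallmatrix}\right)$ on anti-invariants, namely $-2$. So $\beta\alpha$ is invertible, and we let $\mathsf V$ be the kernel of $\beta$.

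If $C$ has $v$ components and $e$ separating nodes, the stalk in degree $2$ has dimension $v-1-e=c-b$.
\end{proof}

\begin{defn}
Let $\mathsf S_{k,e}$ be the motive over $K$ obtained by pulling $\ext^k\mathsf V\otimes\nu_{e*}\eta_e$ back to $\BB$ and pushing forward to a point. Let $\BB_e$ be the smooth proper stack $(\BB\times_{\MM}\Delta^{(e)})_{\rm red}$.
\end{defn}

The local system $\V$ is defined on all curves of compact type, and hence on a dense open subset of $\BB_e$.

\begin{thm}\label{motive}
For every level structure, each $\mathsf S_{k,e}$ is a Chow motive over $K$, with realizations
\[H^{k+i}(\mathsf S_{k,e})=IH^i(\BB_e,\Sym^k\V\otimes\eta_e).\]
For every $n$ there is an isomorphism of Chow motives
\[
h(\XX_n)[\sgn]\cong\bigoplus_{k+e+s=n}\mathsf S_{k,e}\otimes\LL^e\otimes\ext^s(\one\oplus\LL).
\]
\end{thm}

\begin{proof}
Propositions \ref{contraction} and \ref{curve}, equation \eqref{eta} and base change give
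\begin{equation}\label{relative}
h_{\BB}(\XX_n)[\sgn]\cong\bigoplus_{k+e+s=n}(\ext^k\mathsf V\otimes\nu_{e*}\eta_e)|_{\BB}\otimes\LL^e\otimes\ext^s(\one\oplus\LL).
\end{equation}
Pushing forward gives the isomorphism. It exhibits a twist of $\mathsf S_{k,e}$ as a summand of $h(\XX_{k+e})$, so $\mathsf S_{k,e}$ is a Chow motive.

Now realize \eqref{relative} over an algebraic closure. Since $\XX_n$ has quotient singularities, the result is self-dual up to shift and is a sum of shifted simple perverse sheaves \cite{bbd}. By self-duality the average perverse degree of these simple summands is $\dim\BB+n$.

Over the compact type locus, the realization of $\ext^k\mathsf V\otimes\nu_{e*}\eta_e$ is the direct image of $(\Sym^k\V\otimes\eta_e)[-k]$. On $\BB$ it is therefore a sum $I_{k,e}\oplus R_{k,e}$. Here $I_{k,e}$ is the direct image of the intersection complex, in perverse degree $k+\dim\BB_e$, and $R_{k,e}$ is supported away from compact type. The generic point of the support of a simple summand of $R_{k,e}$ is a curve with $b\ge1$, and has codimension at least $c$ in $\BB_e$. By Proposition \ref{curve}, the stalk of $\ext^k\mathsf V$ there vanishes in degrees above $k+c-b$. So this summand has perverse degree strictly less than $k+\dim\BB_e$.

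The average degree of $\ext^s(\one\oplus\LL)$ is $s$. Thus the summands of \eqref{relative} coming from $I_{k,e}$ have average perverse degree
\[k+(\dim\BB-e)+2e+s=\dim\BB+n,\]
and those coming from $R_{k,e}$ have a smaller average. Hence all $R_{k,e}$ vanish.
\end{proof}

\begin{rem}
Take $g=n_0=1$. There are no separating nodes, and for $k\geq1$ the motive $\mathsf S_{k,0}$ realizes $H^1_!(B,\Sym^k\V)$. This includes noncongruence levels. For $\XX_{n-1}=\MM_{1,n}(m)$, consider the direct image of $\Q$ on the coarse modular curve. Its $\sym_n$-alternating part is a summand of its $\sym_{n-1}$-alternating part, so it has no summand supported at a cusp. On the open curve it is given by $\Sym^{n-1}\V$ in degree $n-1$ \cite[Proposition 1]{cf}. This recovers \eqref{genusone}.
\end{rem}

\begin{rem}
For exterior powers of $\V$, there is a related support theorem for compactified Jacobians \cite{msv}.
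\end{rem}

\section{Contribution from the interior}

In this section and the next, $k\ge1$ and $j=k+g$.

\subsection{Two Koszul complexes}
Let $E$ be a vector space with basis $\omega_1,\dots,\omega_g$ and dual basis $\omega^\alpha$. Let $\mu\colon\Sym^2E\to W$ be a linear map \emph{without zero divisors}, meaning that $\mu(xy)\ne0$ whenever $x,y\neq0$. The main example is multiplication of sections of $\omega_C$ on an integral curve $C$.

For each integer $a$, define a complex with terms
\[
\mathsf K_a^i=\Sym^{a-i}E\otimes\Sym^{k-a+i}E^\vee\otimes\ext^iW
\]
and differential $\sum_{\alpha,\beta}(\partial/\partial\omega_\alpha)\otimes\omega^\beta\otimes\mu(\omega_\alpha\omega_\beta)\wedge$. Put $A_r=\Sym^{j+r}E\otimes\Sym^rE$, and define
\[
\delta\colon A_{r+1}\to A_r\otimes W,\qquad x^{j+r+1}\otimes y^{r+1}\mapsto x^{j+r}\otimes y^r\otimes\mu(xy).
\]
We extend $\delta$ to $A_{r+1}\otimes\ext^iW$ by the wedge product. Finally, put $\kappa(x)=\mu(x\omega_1)\wedge\dots\wedge\mu(x\omega_g)$.

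\begin{prop}\label{koszul}
\begin{enumerate}
\item For $i<a$ we have $H^i(\mathsf K_a)=0$ unless $i=a-k\ge g$. Moreover, $H^g(\mathsf K_j)\cong\Sym^jE\otimes\det E$ naturally.
\item For $r\ge0$ the sequence
\[
0\to A_r\xrightarrow\delta A_{r-1}\otimes W\xrightarrow\delta\cdots\xrightarrow\delta A_0\otimes\ext^rW\to\Sym^kE\otimes\ext^{g+r}W
\]
is exact, where the last map is $x^j\otimes w\mapsto x^k\otimes\kappa(x)\wedge w$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\PP$ be the space of lines in $E$. For $d\ge0$, the only cohomology of $\omega_\PP(-d)$ is $H^{g-1}=\Sym^dE$, and linear forms act on these spaces by differentiation. Since $\mu$ has no zero divisors, it embeds $E\otimes\OO(-1)$ as a subbundle of $W\otimes\OO$. Let $Q$ be the quotient.

Put $b=a-k$ and consider the Koszul complex of this subbundle with terms
\[
\mathcal K^i=\omega_\PP(i-a)\otimes\Sym^{i-b}E^\vee\otimes\ext^iW .
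\]
Splitting the subbundle locally shows that its only cohomology sheaf is in degree $b$, and equals $\omega_\PP(-j)\otimes\det E\otimes\ext^{b-g}Q$. This sheaf is zero if $b<g$, and otherwise is embedded in $\mathcal K^b$ by wedging with $\kappa$.

The terms of $\mathcal K$ with $i\le a$ have cohomology only in degree $g-1$, and these groups form the complex $\mathsf K_a$. The terms with $i>a$ have only $H^0$, which vanishes unless $i\ge a+g$. Hence
\begin{equation}\label{bott}
H^i(\mathsf K_a)\cong H^{i-b+g-1}\bigl(\PP,\omega_\PP(-j)\otimes\ext^{b-g}Q\bigr)\otimes\det E\qquad\text{for }i<a.
\end{equation}
The left side vanishes for $i<b$, since $\mathsf K_a^i=0$, and the right side vanishes for $i>b$. This proves (1).

Now take $b=g+r$. Then \eqref{bott} shows that $\omega_\PP(-j)\otimes\ext^rQ$ has cohomology only in degree $g-1$, and that this group embeds in $\mathsf K_a^b=\Sym^kE\otimes\ext^{g+r}W$. Tensor the exact sequence
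\[
0\to\Sym^rE\otimes\OO(-r)\to\Sym^{r-1}E\otimes W\otimes\OO(1-r)\to\cdots\to\ext^rW\otimes\OO\to\ext^rQ\to0
\]
with $\omega_\PP(-j)$. Every term then has cohomology only in degree $g-1$. Taking that cohomology gives (2), up to nonzero scalars in the maps.
\end{proof}

\subsection{The Hodge filtration}

\begin{prop}\label{hodge}
Let $B$ be the interior of a level structure on $\MM_{g,n_0}$. Then $H^i(B,\Sym^k\V)=0$ for $i<\min(g,k)$, and
\[\dim F^{g+1}H^g(B,\Sym^k\V_\CC)\le\dim H^0(B,\Sym^j\E\otimes\det\E).\]
\end{prop}

\begin{proof}
The mixed Hodge structure on $H^i(B,\Sym^k\V)$ has weights $\ge k+i$. Its Hodge filtration is induced from the logarithmic de Rham complex on a compactification \cite{saito}. So $F^pH^i$ is contained in the image of $\mathbb H^i(B,F^p\mathrm{DR})$, where $\mathrm{DR}$ is the algebraic de Rham complex of $\Sym^k\V$ on $B$.

The graded piece $\mathrm{gr}_F^a\mathrm{DR}$ is a complex of vector bundles. Its fiber at $C$ is $\mathsf K_a$, with $E=H^0(\omega_C)$ and $W$ the cotangent space of $B$. Let $i\le g$ and $a>i$. By Proposition \ref{koszul}(1) this complex is exact in degrees $\le i$, with one exception. For $i=g$ and $a=j$ it has the cohomology sheaf $\Sym^j\E\otimes\det\E$ in degree $g$. This proves the inequality, and shows that $F^{i+1}H^i=0$ for $i<g$.

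In the latter case, Hodge symmetry shows that all types $(p,q)$ occurring in $H^i$ have $p,q\le i$. Since $p+q\ge k+i$, the group vanishes when $i<k$.
\end{proof}

\subsection{Holomorphic forms}
From now on $g\ge3$, $n_0=0$, and $B$ is connected, as in \S\ref{forms}. The following is a version of Ichikawa's Koecher principle \cite{ichikawa}.

\begin{prop}\label{koecher}
Every $f\in T_j(\Gamma)$ is regular on $\BB$. Along a divisor of irreducible nodal curves it takes values in $\Sym^j\E_0\otimes\det\E$, where $\E_0\subset\E$ consists of the differentials without residue.
\end{prop}

\begin{proof}
Let $D$ be a boundary divisor with a separating node. One side has genus at least two. Moving the attaching point on that side, and lifting to $\BB$, gives complete curves $R$ which cover a dense subset of $D$ and meet no other boundary divisor. On $R$ the bundles $\E$ and $\V$ are trivial, and $\OO(D)$ has negative degree. The leading coefficient of a pole along $D$ would vanish on every $R$. So there is no pole.

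Now let $D$ have a nonseparating node. Glue a fixed point $p$ of a smooth curve $C'$ of genus $g-1$ to a moving point $q$. The resulting family has exactly one nonseparating node in each fiber, and degree $2-2g$ on the corresponding divisor of $\MM_g$. Its Hodge bundle is an extension
\[
0\to E_0\otimes\OO\to\E\to\OO\to0,\qquad E_0=H^0(\omega_{C'}).
\]
So the same argument, applied to the lifts $R$ of these families, excludes a pole along $D$.

The extension does not split. A splitting would be a holomorphic family of differentials $\eta_q$ with residue $1$ at $q$. For fixed $x\ne p$, the function $q\mapsto\eta_q(x)$ on $C'$ would then have a single simple pole, which is impossible. Hence the extension class $\epsilon\in H^1(R,\OO)\otimes E_0$ is nonzero, also on a finite cover $R$. Filter $\Sym^j\E|_R$ with graded pieces $\Sym^{j-l}E_0\otimes\OO$. If a section has leading term $u\in\Sym^{j-l}E_0$, then $l\,u\,\epsilon=0$ in $H^1(R,\OO)\otimes\Sym^{j-l+1}E_0$. As $\Sym E_0$ is a domain, this forces $l=0$.
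\end{proof}

Let $n=k+1$. On a curve with marked points $p_1,\dots,p_n$, put $z_l=(\int_{p_n}^{p_l}\omega_\alpha)_\alpha\in\CC^g$. For $v\in\CC^g$ define
\[
\Xi(v^j)=\bigwedge_{l=1}^kv^tdz_l\ \wedge\ \bigwedge_{\alpha=1}^g(d\tau\,v)_\alpha .
\]
This is homogeneous of degree $j$ in $v$, so $\Xi$ extends linearly to $\Sym^j\CC^g$. Forms of this kind on Siegel modular varieties are studied in \cite{weissauer}.

\begin{prop}\label{xi}
The map $f\mapsto\Xi(f)$ embeds $T_j(\Gamma)$ in the space of alternating $j$-forms on $X_n$ which extend holomorphically to a resolution of $\XX_n$. In particular, $\Xi(f)$ is closed.
\end{prop}

\begin{proof}
Changing a path of integration adds $\lambda+\tau\lambda'$ to $z_l$, with $\lambda,\lambda'\in\Z^g$. This changes $v^tdz_l$ by a combination of the $(d\tau\,v)_\alpha$, and so does not affect $\Xi$. A change of symplectic basis replaces $v$, $z_l$ and $d\tau$ by $Jv$, $J^{-t}z_l$ and $J^{-t}d\tau J^{-1}$. Again $v^tdz_l$ changes only by such a combination, and the second factor is divided by $\det J$. So $\Xi(f)$ is well defined on $X_n$. It is alternating because the $z_l$ span the standard representation of $\sym_n$.

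Filter forms by their degree along $B$. The leading term of $\Xi(x^j)$ is $x^k\otimes\kappa(x)$, where $\Sym^kE$ is embedded in $H^0(C^n,\Omega^k)$. By Proposition \ref{koszul}(2) with $r=0$, the map $\Xi$ is injective.

Over curves of compact type, $\tau$ and the $z_l$ are holomorphic. At the general point of any other boundary divisor of $\XX_n$, take $a_g$ to be the vanishing cycle. The only pole is then the simple pole of $d\tau_{gg}$, which occurs multiplied by $v_g$. So $\Xi$ has no pole on $\Sym^j\CC^{g-1}$, and $\Xi(f)$ is regular by Proposition \ref{koecher}. Finally, a form which is regular in codimension one on a space with quotient singularities extends to a resolution \cite[1.11]{steenbrink}.
\end{proof}

\section{Comparison of Teichm\"uller and Siegel modular forms}

\subsection{Transverse derivatives}
Consider a holomorphic function $f$ with values in $A_0=\Sym^j\CC^g$, on an open subset of Teichm\"uller space or of $\mathfrak H_g$. We call $f$ \emph{closed} if $d\Xi(f)=0$. Over $\mathfrak H_g$, the $z_l$ are taken to be independent variables. By the computation in Proposition \ref{xi}, this condition does not depend on the symplectic basis. In both cases the map $\mu(\omega_\alpha\omega_\beta)=d\tau_{\alpha\beta}$ to the cotangent space has no zero divisors.

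\begin{prop}\label{prolong}
The function $f$ is closed if and only if there are holomorphic functions $f_r$ with values in $A_r$, for $r\ge0$, such that
\[f_0=f,\qquad df_r=\delta f_{r+1}.\]
The $f_r$ are unique, and the existence of $f_1$ is already sufficient.
\end{prop}

\begin{proof}
For constant $x$, the form $\Xi(x^j)$ is closed and $\mu(xy)\wedge\Xi(x^j)=0$. So $df=\delta f_1$ implies that $f$ is closed. Conversely, the leading term of $d\Xi(f)$ is, up to sign, the image of $df$ in $\Sym^kE\otimes\ext^{g+1}W$. If it vanishes, Proposition \ref{koszul}(2) gives a unique $f_1$. Suppose $f_r$ has been found, with $r\geq1$. The coefficients $d\tau_{\alpha\beta}$ of $\delta$ are closed, so $\delta(df_r)=\pm\,ddf_{r-1}=0$. The same proposition gives a unique $f_{r+1}$.
\end{proof}

This is the prolongation of a differential equation in the sense of Spencer. For a symmetric matrix $S$, let $\iota_S\colon A_{r+1}\to A_r$ be defined like $\delta$, with $x^tSy$ in place of $\mu(xy)$. These maps commute with each other and with $\delta$. Hence
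\[\partial_Sf:=\iota_Sf_1\]
is again closed, with prolongation $(\iota_Sf_{r+1})_r$. We obtain commuting operators $\partial_S$ on closed functions, with the following properties.
\begin{enumerate}
\item[(a)] For a vector field $\xi$ we have $\xi f=\partial_{\xi\tau}f$. In particular, on $\mathfrak H_g$ the $\partial_S$ are the ordinary derivatives.
\item[(b)] Write $\partial_S=\tr(S\partial)$, with $\partial$ a symmetric matrix of operators. The $3\times3$ minors of $\partial$ vanish, because those of $xy^t+yx^t$ do.
\item[(c)] A closed function on $\mathfrak H_g$ which vanishes on all Jacobians is zero. Indeed, by uniqueness all its $f_r$, and hence all its derivatives, vanish there too.
\end{enumerate}

\begin{prop}\label{regular}
Let $f\in T_j(\Gamma)$ and $P\in\BB$. In a basis adapted to $P$, every $f_r$ is holomorphic at $P$.
\end{prop}

\begin{proof}
By Proposition \ref{koecher} this holds for $r=0$, and we use induction. The map $\delta\colon A_{r+1}\otimes\OO\to A_r\otimes\Omega^1(\log)$ is holomorphic near $P$. By Proposition \ref{koszul}(2) it is injective on the fiber at every irreducible stable curve. So $f_{r+1}$ is meromorphic, and holomorphic at irreducible curves.

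Now let $D$ be a divisor with a separating node, and let $R\subset D$ be a complete curve as in Proposition \ref{koecher}. Any symplectic basis extends over a neighborhood of $R$. So $f_{r+1}$ is a single-valued meromorphic function on that neighborhood, with poles only along $D$. Negativity of $\OO(D)$ excludes a pole, as before. The remaining points have codimension at least two.
\end{proof}

\subsection{The Torelli group}

\begin{prop}\label{torelli}
Every $f\in T_j(\Gamma)$ is invariant under the Torelli group.
\end{prop}

\begin{proof}
Shrinking $\Gamma$, we may assume that it is normal and that all $m_i$ equal some $N$. The Torelli group is generated by bounding pair maps \cite{johnson}. Let $\varphi$ be one of them. It acts with finite order on $T_j(\Gamma)$, so we may assume that $f\ne0$ is an eigenvector.

Pinching the bounding pair gives a point $P\in\BB$ with two nodes, whose vanishing cycles agree up to sign. Choose an adapted basis and local coordinates $s_1,s_2,u$ centered at $P$. Then $\varphi$ fixes the frame $\omega_\alpha$ and acts by $(s_1,s_2,u)\mapsto(\zeta s_1,\zeta^{-1}s_2,u)$, with $\zeta^N=1$. By uniqueness, every $f_r$ transforms with the same eigenvalue as $f$.

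Let $\xi=s_1\partial/\partial s_1-s_2\partial/\partial s_2$. By \eqref{log}, the matrix $\xi\tau$ is holomorphic and vanishes at $P$. By Proposition \ref{regular} we can choose $r$ so that the order of vanishing of $f_r$ at $P$ is minimal. Then $\xi f_r=\iota_{\xi\tau}f_{r+1}$ vanishes to higher order than $f_r$. So the lowest order terms of $f_r$ are killed by $\xi$, and contain $s_1$ and $s_2$ to equal powers. They are fixed by $\varphi$, so the eigenvalue is $1$.
\end{proof}

\subsection{Fourier expansions}
By Proposition \ref{torelli} and the congruence subgroup property, any $f\in T_j(\Gamma)$ is invariant under the kernel of $\Mod_g\to\Sp(2g,\Z/m)$ for some $m$. We now let $\BB$ be the level structure of this kernel, with all $m_i=m$. Fix a symplectic basis. A \emph{cut system} $\mathbf c$ is a system of $g$ disjoint oriented simple closed curves whose classes $c_\alpha$ form a basis of $\Z^g=\langle a_1,\dots,a_g\rangle$.

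Pinching $\mathbf c$ defines a stratum of $\BB$ of irreducible rational curves. Let $Z_{\mathbf c}$ be the normalization of its closure, with the $g$ nodes and their branches labelled. It is smooth, proper and unramified over $\BB$, so it has tubular and infinitesimal neighborhoods. Our basis is adapted to every point of $Z_{\mathbf c}$. The monodromy near $Z_{\mathbf c}$ fixes the frame $\omega_\alpha$ and acts on $\tau$ by translations. These translations form a full lattice, since they include the $m$th powers of twists along curves of classes $c_\alpha$ and $c_\alpha+c_\beta$. Write $q^T=\exp(2\pi i\tr T\tau)$.

\begin{prop}\label{fourier}
There are vectors $a_{\mathbf c}(T)\in\Sym^j\CC^g$, indexed by rational symmetric matrices of rank at most two with bounded denominators, such that for every polynomial $p$
\[
p(\partial)f=\sum_Tp(2\pi iT)\,a_{\mathbf c}(T)\,q^T
\]
in the formal completion along $Z_{\mathbf c}$. Each term $a_{\mathbf c}(T)q^T$ is regular along $Z_{\mathbf c}$ and is a closed function on $\mathfrak H_g$. Only finitely many terms vanish to order less than a given bound.
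\end{prop}

\begin{proof}
Let $\mathcal N=\CC[\partial]f$. By Proposition \ref{regular}, its elements are single-valued and holomorphic near $Z=Z_{\mathbf c}$. Let $\mathcal N_d$ consist of those vanishing to order at least $d$ along $Z$. Since $Z$ is proper, $\mathcal N/\mathcal N_d$ is finite-dimensional.

The general point of $Z$ is an irreducible curve. Near it, $\partial_S$ is the exterior derivative into $\Omega^1(\log)$ followed by a holomorphic bundle map. So $\partial_S$ preserves each $\mathcal N_d$. Let $\xi=\sum_\alpha s_\alpha\partial/\partial s_\alpha$. By \eqref{log}, the restriction of $\xi\tau$ to $Z$ is a constant matrix $S_0$. By (a), the operator $\partial_{S_0}$ acts on $\mathcal N_d/\mathcal N_{d+1}$ as multiplication by $d$. Thus each joint eigenvalue $2\pi iT$ of $\partial$ occurs in at most one graded piece. The completion $\varprojlim\mathcal N/\mathcal N_d$ is therefore a product of finite-dimensional generalized eigenspaces $\mathcal N^T$.

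The elements of $\mathcal N^T$ are formal functions along $Z$. On this space, (a) is a linear system with constant coefficients in $\tau$. Solving it gives $w=q^TP(\tau)$ for each $w\in\mathcal N^T$, with $P$ a vector-valued polynomial. But $w$ is single-valued, and hence unchanged by a full lattice of translations of $\tau$. So $P$ is constant, and if $w\neq0$ then $T$ lies in the dual lattice. The same formula expresses $(\partial_S-2\pi i\tr ST)w$ through the derivative of $P$, so $w$ is an eigenvector.

Decomposing $f$ into its components gives the expansion. By (b), each $T$ has rank at most two. The condition that the first derivatives $\partial_Sw$ come from an element of $A_1$ is linear with constant coefficients. It holds on $\mathcal N$, and hence on the completion. By Proposition \ref{prolong}, each term is therefore closed on $\mathfrak H_g$.
\end{proof}

\begin{prop}\label{growth}
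The coefficient $a_{\mathbf c}(T)$ vanishes unless $T$ is positive semidefinite, and it is bounded by a polynomial in the entries of $T$.
\end{prop}

\begin{proof}
We may assume that $c_\alpha=a_\alpha$. Suppose $\mathbf c'$ arises from $\mathbf c$ by a handle slide, which replaces one curve by its band sum with another. The $g+1$ curves involved are disjoint, so pinching them gives a point $P$ common to $Z_{\mathbf c}$ and $Z_{\mathbf c'}$. In the completed local ring at $P$ we have
\[
\sum_Tp(2\pi iT)\bigl(a_{\mathbf c}(T)-a_{\mathbf c'}(T)\bigr)q^T=0
\]
for all $p$. Given $T_1$, only finitely many other terms of either expansion vanish at $P$ to order at most that of $q^{T_1}$. Choose $p$ to kill these and not the term $T_1$. This gives $a_{\mathbf c}(T_1)=a_{\mathbf c'}(T_1)$.

Elementary matrices and signed permutations generate $\GL(g,\Z)$. So for each $U\in\GL(g,\Z)$ there is a cut system $\mathbf c'$, whose classes are the columns of $U$, with $a_{\mathbf c'}=a_{\mathbf c}$. If $a_{\mathbf c}(T)\ne0$ then $q^T$ is regular along $Z_{\mathbf c'}$. By \eqref{log}, $c^tTc\ge0$ for every primitive vector $c$. So $T$ is positive semidefinite.

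Since $T$ has rank at most two, the Euclidean algorithm gives $U$ with $U^tTU=T_0\oplus0$, where $T_0$ is of size $2\times2$. The entries of $U$ and $U^{-1}$ can be bounded by a polynomial in those of $T$. A mapping class $\varphi$ carrying $\mathbf c$ to $\mathbf c'$ acts by $\tau\mapsto U\tau U^t+S$, with $S$ integral. So up to a root of unity, $a_{\mathbf c'}(T)$ is the image under $\Sym^jU^{-t}$ of the coefficient of $\varphi^*f$ at $T_0\oplus0$ along $Z_{\mathbf c}$. There are only finitely many forms $\varphi^*f$. It therefore suffices to bound $a_{\mathbf c}(T_0\oplus0)$.

Pinch $c_3,\dots,c_g$ and a curve separating the first two handles from the rest, and keep the part of genus $g-2$ fixed. On this locus $\E=\E_2\oplus\OO^{g-2}$, where $\E_2$ is the Hodge bundle in genus two. So $f$ restricts to a section of $\Sym^j(\E_2\oplus\OO^{g-2})\otimes\det\E_2$ on the level $m$ cover of $\MM_{2,1}$. The compact type part of this cover maps properly onto the Siegel threefold of level $m$, with connected fibers. Hence the restriction is a vector-valued Siegel modular form of degree two. Only the terms with $T=T_0\oplus0$ survive on this locus, so up to roots of unity the $a_{\mathbf c}(T_0\oplus0)$ are its Fourier coefficients. These have polynomial growth.
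\end{proof}

\begin{thm}\label{siegel}
Let $g\ge3$ and $j>g$, and let $\Gamma$ be any finite index subgroup of $\Mod_g$. Then pullback along the period map is an isomorphism $M_j(\overline\Gamma)\to T_j(\Gamma)$.
\end{thm}

\begin{proof}
Let $f\in T_j(\Gamma)$. By Proposition \ref{growth}, the series $\tilde f=\sum a_{\mathbf c}(T)q^T$ converges to a closed function on $\mathfrak H_g$. Its pullback has the same Taylor expansion as $f$ at a general point of $Z_{\mathbf c}$, so it equals $f$. The transform of $\tilde f$ by any element of $\overline\Gamma$ is also closed and pulls back to $f$. By (c) it equals $\tilde f$. So $\tilde f\in M_j(\overline\Gamma)$.

Each term of \eqref{theta} is closed, with $f_1$ a multiple of $v^{j+1}\otimes\bar v$. So all elements of $M_j(\overline\Gamma)$ are closed, and injectivity follows from (c).
\end{proof}

\section{Theta series and cusp form motives}

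We keep the assumptions that $g\ge3$, $n_0=0$ and $\BB$ is an arbitrary connected level structure.

\begin{thm}\label{ES}
Let $n\ge g+2$ and $j=n+g-1$. Then $H^d(X_n)[\sgn]=0$ for $d<j$. The group $H^j(X_n)[\sgn]\cong H^g(B,\Sym^{n-1}\V)$ is pure of weight $j$, and $\Xi$ induces an isomorphism
\[
M_j(\overline\Gamma)\oplus\overline{M_j(\overline\Gamma)}\xrightarrow{\ \sim\ }H^j(X_n,\CC)[\sgn].
\]
The two summands have Hodge types $(j,0)$ and $(0,j)$.
\end{thm}

\begin{proof}
As in \cite{cf,petersen}, the space $X_n$ has the same alternating cohomology as the $n$th fibered power of the universal curve over $B$. Indeed, each stratum of the complement is fixed pointwise by a transposition. This gives the claim with compact supports, and then in general by duality. By the Leray spectral sequence, the graded pieces of $H^d(X_n)[\sgn]$ are
\begin{gather*}
H^{d-n+1}(B,\Sym^{n-1}\V),\qquad H^{d-n}(B,\Sym^n\V),\\
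H^{d-n}(B,\Sym^{n-2}\V)(-1),\qquad H^{d-n-1}(B,\Sym^{n-1}\V)(-1).
\end{gather*}
Since $n-2\ge g$, Proposition \ref{hodge} shows that for $d\le j$ all of them vanish, except for $H=H^g(B,\Sym^{n-1}\V)$ when $d=j$.

Holomorphic $j$-forms on a smooth compactification inject into $H^j(X_n,\CC)$ as classes of type $(j,0)$. So Proposition \ref{xi} embeds $T_j(\Gamma)$ in $F^{g+1}H_\CC$. By Proposition \ref{hodge} this embedding is onto. Hence $(j,0)$ is the only type $(p,q)$ in $H$ with $p>g$, and $(0,j)$ is the only one with $q>g$. There are no others, since $p+q\ge j>2g$. The result now follows from Theorem \ref{siegel}.
\end{proof}

\begin{rem}
The vanishing range is sharp for every such $g$ and $n$. Indeed, \eqref{theta} is nonzero when $\phi$ is the characteristic function of $v_0+N\Z[\sqrt{-1}]^g$, with $v_0\ne0$ and $N$ large. So $H^{n+g-1}(\M_{g,n}(m))[\sgn]\ne0$ for all sufficiently divisible $m$. In level one this group vanishes. A form whose Fourier coefficients have rank at most two is determined by its image in degree two under the Siegel operator, and there are no nonzero forms of weight $\Sym^j\otimes\det$ for $\Sp(4,\Z)$ \cite[\S2.1]{petersenA2}.
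\end{rem}

Let $D$ be a component of $\BB_1$ parametrizing curves with an elliptic tail. The monodromy of the tail over the open stratum $D^\circ$ is a finite index subgroup $\Gamma_D\subset\SL(2,\Z)$. Let $Y_D$ be the corresponding modular curve.

\begin{thm}\label{cusp}
Let $n\ge4$. Then $H^d(\XX_n)[\sgn]=0$ for $d\le n$, and
\[
H^{n+1}(\XX_n)[\sgn]\cong\bigoplus_DH^1_!(Y_D,\Sym^{n-2}\V)(-1).
\]
Thus $H^{n+1}(\XX_n)[\sgn]$ is a Tate twist of the cohomology attached to cusp forms of weight $n$ for the groups $\Gamma_D$.
\end{thm}

\begin{proof}
Write $I^i_{k,e}=IH^i(\BB_e,\Sym^k\V\otimes\eta_e)$. In Theorem \ref{motive}, this group contributes to degree $n+i+e$ when $s=0$ or $2$, and to degrees $n+i+e\pm1$ when $s=1$. So only the following groups contribute to degrees $\le n+1$:
\[
I^0_{k,e}\ \ (k\ge1),\qquad I^1_{k,0}\ \ (k\ge2),\qquad I^2_{n-1,0},\qquad I^1_{n-2,1}.
\]
The last one occurs once, in degree $n+1$ and with twist $(-1)$.

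The groups $I^0_{k,e}$ vanish for $k\ge1$. Indeed, the Zariski closure of the monodromy contains a product of symplectic groups with a dense orbit on the fiber of $\V$. The group $I^1_{k,0}$ injects into $H^1(B,\Sym^k\V)$, which vanishes for $k\geq2$ by Proposition \ref{hodge}.

Let $k=n-1\geq3$. Let $B'\subset\BB$ be the locus of curves with at most one node, and let $u\colon B\to B'$ be the inclusion. By the cosupport condition, $I^2_{k,0}$ injects into $H^2(B',u_*\Sym^k\V)$. Since $H^2(B,\Sym^k\V)=0$, the latter group is a quotient of $H^0(B',R^1u_*\Sym^k\V)$. Along a boundary divisor, let $V_0$ be the subspace of the fiber of $\V$ fixed by the local monodromy. The stalk of $R^1u_*\Sym^k\V$ is dual to $\Sym^kV_0$. So a section is a monodromy-invariant polynomial of degree $k$ on $V_0$. For a separating node it vanishes as before. For a nonseparating node with vanishing cycle $c$, we have $V_0=c^\perp$. The Zariski closure of the monodromy contains the stabilizer of $c$ in the symplectic group, which has a dense orbit on $c^\perp$. Hence $I^2_{n-1,0}=0$.

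Finally let $k=n-2\ge2$. For a component $D$ of $\BB_1$, the first intersection cohomology is the lowest weight part of $H^1(D^\circ,\Sym^k\V\otimes\eta_1)$. Up to a finite gerbe, $D^\circ$ has a Galois cover $U_1\times U_2$, with $U_i$ a connected Galois cover of $\M_{g_i,1}$ and $g_1+g_2=g$. By the K\"unneth formula,
\[
H^1(U_1\times U_2,\Sym^k\V)=H^1(U_1,\Sym^k\V)\oplus H^1(U_2,\Sym^k\V).
\]
By Proposition \ref{hodge}, a summand vanishes unless $g_i=1$. So only divisors of elliptic tails contribute. On these $\eta_1$ is trivial, since $g\ge3$, and taking Galois invariants gives $H^1(Y_D,\Sym^k\V)$. Its lowest weight part is the parabolic cohomology.
\end{proof}

\begin{rem}
For a connected component of $\MM_{g,n}(m)$, every $\Gamma_D$ is the principal congruence subgroup $\Gamma(m)$. The number of divisors $D$ is the index of $\SL(2,\Z/m)\times\Sp(2g-2,\Z/m)$ in $\Sp(2g,\Z/m)$. So in every genus $g\ge3$, the alternating cohomology in degree $n+1$ consists of that many twisted copies of the cusp form cohomology of $\Gamma(m)$ which appears in \eqref{genusone}.
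\end{rem}

\end{document}
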